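# Monotonicity and enclosure methods without sign conditions for bounded measurable media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that boundary measurements for the heat or wave equation determine the convex hull of any bounded measurable isotropic perturbation of a homogeneous medium. No sign, jump or smoothness condition is imposed. The proof rests on a monotonicity inequality for logarithms of exponential solutions. We also show that every invisible bounded anisotropic medium comes from a bi-Lipschitz change of variables, and that a smooth isotropic medium without periodic rays is uniquely determined among all bounded measurable isotropic media.

## 1. Introduction

We study the detection of inclusions in media whose coefficients are only measurable. Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a ball, and let $L^\infty_+$ denote the bounded measurable functions with positive essential infimum. A *medium* consists of a conductivity $\sigma\in L^\infty_+$ and a density $\rho\in L^\infty_+$, both equal to $1$ near $\partial\Omega$ and outside $\Omega$. In an *anisotropic* medium, $\sigma$ is instead a bounded, symmetric, uniformly positive matrix field. The inclusion is the essential support
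$$D=\operatorname{supp}(|\sigma-1|+|\rho-1|).$$
For $\lambda\ge0$ consider the problem
$$-\operatorname{div}(\sigma\nabla u)+\lambda\rho u=0\ \text{ in }\Omega,\qquad u=f\ \text{ on }\partial\Omega,\tag{1.1}$$
and its Dirichlet–Neumann (DN) map $\Lambda(\lambda)f=\partial_\nu u|_{\partial\Omega}$.

By the Laplace transform, boundary measurements for all positive times for either of the equations
$$\rho\,\partial_tu=\operatorname{div}(\sigma\nabla u),\qquad \rho\,\partial_t^2u=\operatorname{div}(\sigma\nabla u)$$
determine $\Lambda(\lambda)$ for all $\lambda$. By analyticity, so does $\Lambda(\lambda)$ on any interval. Recovering a medium from this family is a form of Gel'fand's inverse problem.

Brander, Harrach, Kar and Salo [6] combined a monotonicity inequality with exponential solutions to find the convex hull of an inclusion for the $p$-Laplace equation. They need no regularity or jump condition, but $\sigma-1$ must have one sign. Sign conditions, at least near the outer boundary of the inclusion, are common to the monotonicity method [8, 14, 27] and the enclosure method [15], including its time-domain versions [16, 17]. Without them, even the visibility of a measurable inclusion is in question when $n\geq 3$. Our main result removes the sign condition for the dynamical problem.

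**Theorem 1.1.** *For every isotropic medium, the family $\Lambda(\lambda)$, $\lambda\ge0$, determines the convex hull of $D$ by an explicit formula.*

We also characterize invisibility. Write $\Lambda_0(\lambda)$ for the DN map of the medium $\sigma=\rho=1$.

**Theorem 1.2.** *An anisotropic medium satisfies $\Lambda(\lambda)=\Lambda_0(\lambda)$ for all $\lambda\geq0$ if and only if there is a bi-Lipschitz map $\Phi$ of $\overline\Omega$ onto itself, fixing $\partial\Omega$ pointwise, such that*
$$\rho=\det D\Phi,\qquad D\Phi\,\sigma\,D\Phi^T=\rho I.\tag{1.2}$$
*Finitely many explicit measurements decide whether this is the case.*

Finally, we allow a variable background.

**Theorem 1.3.** *Let $(\sigma_0,\rho_0)$ be a smooth isotropic medium whose travel time metric $(\rho_0/\sigma_0)\,dx^2$ has no closed geodesic. If an isotropic medium $(\sigma,\rho)$ has the same DN maps for all $\lambda\ge0$, then $\sigma=\sigma_0$ and $\rho=\rho_0$ almost everywhere.*

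The hypothesis holds for every nontrapping background. We do not prove uniqueness between two arbitrary measurable media, and we make no claim about data at a single frequency.

Let us describe the method. The usual monotonicity inequality comes from inserting a background solution into the Dirichlet principle of the unknown medium. The result contains the factor $\sigma-1$, which explains the sign condition. We instead insert a nonlinear function of two exponential solutions of the unknown medium. If $w$ and $u$ solve (1.1) at suitable frequencies, the energy of $w\log(u/w)$ can be computed from the data. Its excess over the minimal energy is a measurable quantity that is nonnegative for every medium and zero for the homogeneous one.

As in [6], the exponential weight concentrates this quantity in a half-space. We show that it can be exponentially small there only if the medium is locally a conformal image of the homogeneous one. Theorem 1.3 uses the same local conclusion, with domains of influence in place of half-spaces.

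For smooth media, Gel'fand's problem is solved by the boundary control method of Belishev and Kurylev [4, 5, 18], together with Tataru's theorem [28]. There are extensions to metrics with bounded curvature [1] and to piecewise smooth speeds [7]. They use unique continuation in the unknown medium, which fails for rough coefficients when $n\ge3$ [11]. Our proofs never use it in the unknown medium.

Nachman [22] recovered both coefficients from two frequencies under smoothness assumptions. For the static problem with $n\ge3$, uniqueness is known for Lipschitz conductivities [9] and has recently been announced for $W^{1,n}$ conductivities [10] and for smooth metrics [25]. See [20, 21] for local rigidity of Euclidean and conformally Euclidean metrics. Measurable conductivities in the plane are treated in [2, 3].

The invisibility of the media (1.2) goes back to an observation of Tartar [19]. The closest predecessor of Theorem 1.2 is the work of Oksanen, Rakesh and Salo [24], who distinguish the flat metric from other smooth metrics with finitely many plane waves. To our knowledge, all three theorems are new for measurable $\sigma$ in dimensions $n\ge3$.

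Section 2 collects facts on exponential solutions and on harmonic conformal maps. Section 3 proves the monotonicity inequality and Theorem 1.2. The enclosure method is developed in Section 4, and Section 5 treats variable backgrounds.

## 2. Notations and preliminaries

### 2.1. The DN map and exponential solutions

In this subsection and in Section 3, $\sigma$ may be anisotropic. Set
$$E_\lambda(u,v)=\int_\Omega(\sigma\nabla u\cdot\nabla v+\lambda\rho uv)\,dx,\qquad E_\lambda(u)=E_\lambda(u,u),$$
and let $E^0_\lambda$ be the same form for the homogeneous medium. If $u$ solves (1.1), then $\langle\Lambda(\lambda)f,g\rangle=E_\lambda(u,g)$ for $g\in H^1(\Omega)$. The Dirichlet principle reads
$$E_\lambda(\varphi)=\langle\Lambda(\lambda)f,f\rangle+E_\lambda(\varphi-u),\qquad \varphi\in f+H^1_0(\Omega).\tag{2.1}$$
Differentiating the minimal energy in $\lambda$ gives
$$\langle\Lambda'(\lambda)f,f\rangle=\int_\Omega\rho u^2\,dx.\tag{2.2}$$

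Taking $\Omega$ to be a ball is no restriction. Suppose the DN maps are measured on an open set $\Omega'\Subset\Omega$ outside which the medium is known. Then $\langle\Lambda(\lambda)f,f\rangle$ is obtained by minimizing the sum of the measured quadratic form and the known energy on $\Omega\setminus\Omega'$.

Write $\|v\|_{\lambda,D}^2=\int_D(|\nabla v|^2+\lambda v^2)\,dx$.

**Lemma 2.1.** *Let $v,v'$ solve (1.1) for the homogeneous medium, and let $u$ solve (1.1) with the boundary value of $v$. Then, with $C$ independent of $\lambda$,*
$$E_\lambda(u-v)\le C\|v\|_{\lambda,D}^2,\qquad |\langle(\Lambda-\Lambda_0)(\lambda)v,v'\rangle|\le C\|v\|_{\lambda,D}\|v'\|_{\lambda,D}.$$

*Proof.* Apply the Cauchy–Schwarz inequality to the identities
$$E_\lambda(u-v)=-(E_\lambda-E^0_\lambda)(v,u-v),\qquad \langle(\Lambda-\Lambda_0)(\lambda)v,v'\rangle=(E_\lambda-E_\lambda^0)(u,v').\qquad\square$$

For $\zeta\in\mathbb R^n$ let $f_\zeta(x)=e^{\zeta\cdot x}$. Let $u_\zeta$ solve (1.1) with $\lambda=|\zeta|^2$ and $f=f_\zeta$. The support function
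$$h(\zeta)=\sup_{x\in D}\zeta\cdot x$$
determines the convex hull of $D$.

**Lemma 2.2 (Exponential solutions).**

(a) *The function $u_\zeta$ is continuous and positive on $\overline\Omega$. Its logarithm $F$ belongs to $H^1\cap L^\infty$ and satisfies*
$$\operatorname{div}(\sigma\nabla F)+\sigma\nabla F\cdot\nabla F=|\zeta|^2\rho.\tag{2.3}$$

(b) *For $\zeta\ne0$ we have $\|u_\zeta-f_\zeta\|_{L^2(\Omega)}\le Ce^{h(\zeta)}$.*

(c) *For each ball $B'\Subset\Omega$ there are $C$ and $\beta\in(0,1)$ such that, for large $\tau$ and $|\zeta|\le2\tau$,*
$$|\log u_\zeta(x)-\log u_\zeta(y)|\le C\tau|x-y|^\beta,\qquad x,y\in B'.$$

*Proof.* Part (a) follows from the maximum principle, the Harnack and Hölder estimates [13, Chapter 8], and the chain rule. Part (b) follows from Lemma 2.1.

For (c), rescale a ball of radius comparable to $1/\tau$ to unit size. The Harnack and Hölder estimates bound the difference by $C(\tau|x-y|)^\beta$ when $|x-y|\le1/\tau$. A chain of such balls gives the bound $C\tau|x-y|$ otherwise. $\square$

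### 2.2. Harmonic conformal maps

We use two classical results for maps from a domain in $\mathbb R^n$ to $\mathbb R^n$.

- **Černavskii–Väisälä** [30]. A continuous, discrete, open map is either sense-preserving or sense-reversing. Hence its Jacobian has the same sign at all points of differentiability where it is nonzero.
- **Liouville** [26]. A nonconstant locally Lipschitz map whose differential is almost everywhere a positive multiple of a rotation is a Möbius map if $n\ge3$, and is holomorphic if $n=2$.

The next lemma is a measurable counterpart of Fuglede's theorem that harmonic morphisms are open [12].

**Lemma 2.3.** *Let $B$ be a ball, $\gamma$ a bounded, symmetric, uniformly positive matrix field on $B$, and $m\in L^\infty_+(B)$. Suppose $\Phi\in H^1(B;\mathbb R^n)$ satisfies*
$$\operatorname{div}(\gamma\nabla\Phi_i)=0,\qquad\gamma\nabla\Phi_i\cdot\nabla\Phi_j=m\delta_{ij}.$$
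*Then $\Phi$ is Lipschitz, discrete and open, and $\det D\Phi$ has a constant sign almost everywhere.*

*Proof.* The second equation shows that $D\Phi$ and its inverse are bounded. Thus $\Phi$ is Lipschitz and $\theta=m/|\det D\Phi|\in L^\infty_+$. For bounded Borel $\chi$ with compact support in $B$, put
$$N_\chi(y)=\sum_{\Phi(x)=y}\theta(x)\chi(x).$$
This function is integrable with compact support. By the area formula,
$$\int N_\chi\varphi\,dy=\int\chi\,(\varphi\circ\Phi)\,m\,dx.$$
For $\chi\in C_c^\infty(B)$ and smooth $\varphi$, test the first equation with $\chi\,(\varphi\circ\Phi)$. This gives
$$\partial_iN_\chi=N_{\chi_i},\qquad\chi_i=m^{-1}\gamma\nabla\Phi_i\cdot\nabla\chi.\tag{2.4}$$
Hence $|\nabla N_\chi|\le C_\chi N_{\tilde\chi}$ for any cutoff $\tilde\chi\ge0$ that equals $1$ on $\operatorname{supp}\chi$.

So if $N_\chi\in L^q$ for all $\chi\in C_c^\infty(B)$, then $N_\chi\in W^{1,q}$ for all such $\chi$. Starting from $q=1$, finitely many Sobolev embeddings show that these functions are bounded, and then Lipschitz. We use their continuous representatives.

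By the area formula, preimages of null sets are null. Therefore, for smooth $\chi\ge0$ and $c=\operatorname{ess\,inf}\theta$,
$$N_\chi(\Phi(x))\ge c\,\chi(x)$$
for almost every $x$, and by continuity for every $x$. Since $N_\chi$ vanishes outside $\Phi(\operatorname{supp}\chi)$, the map $\Phi$ is open.

Suppose $k$ points of a compact set $K\subset B$ have the same image $y$. Cutoffs with disjoint supports around them give $kc\le N_{\tilde\chi}(y)$, where $\tilde\chi$ is a fixed cutoff equal to $1$ near $K$. Thus $\Phi$ is discrete. The last assertion follows from the Černavskii–Väisälä theorem. $\square$

**Lemma 2.4 (Local rigidity).** *Let $(\sigma,\rho)$ and $(\sigma_0,\rho_0)$ be isotropic media, the second one smooth, and let $B$ be a ball. Suppose $a\in H^1(B)\cap L^\infty_+(B)$ and $\Phi\in H^1(B;\mathbb R^n)$ satisfy*
$$\operatorname{div}(\sigma\nabla a)=0,\qquad
\operatorname{div}\Big(\frac{a^2\sigma}{\sigma_0\circ\Phi}\nabla\Phi_i\Big)=0,\qquad
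\frac\sigma\rho\nabla\Phi_i\cdot\nabla\Phi_j=\Big(\frac{\sigma_0}{\rho_0}\circ\Phi\Big)\delta_{ij}.\tag{2.5}$$
*If $\Phi(x)=x$, $a=1$ and $\sigma=\sigma_0$ on a nonempty open subset of $B$, then $(\sigma,\rho)=(\sigma_0,\rho_0)$ in $B$.*

*Proof.* Lemma 2.3 applies, so $\det D\Phi>0$ almost everywhere. By Liouville's theorem $\Phi$ is real analytic, and hence it is the identity.

The second equation now says that $a^2\sigma/\sigma_0$ is constant, and the constant is $1$. The third gives $a^2\rho=\rho_0$. The first becomes $\operatorname{div}(\sigma_0\nabla a^{-1})=0$. Unique continuation for this smooth equation yields $a=1$. $\square$

## 3. Monotonicity method

Let $\eta,\xi\in\mathbb R^n$ with $\eta\cdot\xi=0$. Put
$$\lambda=|\eta|^2,\qquad\mu=|\eta|^2+|\xi|^2,\qquad\ell(x)=\xi\cdot x.$$
Our test quantity, which is determined by the data, is
$$\begin{aligned}J(\eta,\xi)={}&\langle\Lambda(\lambda)f_\eta,(1+\ell^2)f_\eta\rangle+|\xi|^2\langle\Lambda'(\lambda)f_\eta,f_\eta\rangle\\&-\langle\Lambda(\lambda)(\ell f_\eta),\ell f_\eta\rangle-\langle\Lambda(\mu)f_{\eta+\xi},f_{\eta-\xi}\rangle.\end{aligned}\tag{3.1}$$
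Let $v$ solve (1.1) at frequency $\lambda$ with boundary value $\ell f_\eta$, and set $k_\eta(\xi)=v/u_\eta$. The map $\xi\mapsto k_\eta(\xi)$ is linear.

**Theorem 3.1 (Monotonicity inequality).** *For every anisotropic medium, the function*
$$q=\log u_{\eta+\xi}-\log u_\eta-k_\eta(\xi)$$
*belongs to $H^1_0(\Omega)$, and*
$$J(\eta,\xi)=E_\lambda(u_\eta q)=\int_\Omega u_\eta^2\,\sigma\nabla q\cdot\nabla q\,dx\ \ge0.\tag{3.2}$$
*For the homogeneous medium, $J=0$.*

We first deduce a precise form of Theorem 1.2. Let $\Xi$ consist of the standard basis vectors $e_i$ and the vectors $(e_i+e_j)/\sqrt2$ with $i<j$. For $\xi\in\Xi$,
$$J(0,\xi)=\langle\Lambda'(0)1,1\rangle-\langle\Lambda(0)\ell,\ell\rangle-\langle\Lambda(1)f_\xi,f_{-\xi}\rangle.$$

**Corollary 3.2.** *For an anisotropic medium the following are equivalent.*

(a) *$\Lambda(\lambda)=\Lambda_0(\lambda)$ for all $\lambda\ge0$.*

(b) *$J(0,\xi)=0$ for the $n(n+1)/2$ vectors $\xi\in\Xi$.*

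(c) *The medium has the form (1.2), with $\Phi$ as in Theorem 1.2.*

*Proof.* Theorem 3.1 shows that (a) implies (b). If (c) holds, then $E_\lambda(v\circ\Phi)=E^0_\lambda(v)$ for every $v\in H^1(\Omega)$, which gives (a).

Assume (b). Let $\Phi_i$ solve $\operatorname{div}(\sigma\nabla\Phi_i)=0$ with boundary value $x_i$. Since $u_0=1$, we have $k_0(\xi)=\xi\cdot\Phi$. Hence (3.2) gives $\log u_\xi=\xi\cdot\Phi$ for $\xi\in\Xi$. Inserting this in (2.3) and polarizing, we obtain
$$\sigma\nabla\Phi_i\cdot\nabla\Phi_j=\rho\,\delta_{ij}.$$
Thus Lemma 2.3 applies with $\gamma=\sigma$ and $m=\rho$.

The degree of $\Phi$ is $1$ on $\Omega$ and $0$ outside $\overline\Omega$. Its Jacobian has a constant sign, which must therefore be positive. It follows that almost every point of $\Omega$ has exactly one preimage, and almost every exterior point has none. As $\Phi$ is open, it is injective on $\Omega$ and maps $\Omega$ into itself. It is onto because its degree is $1$.

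We now have $N_\chi=(\theta\chi)\circ\Phi^{-1}$. Taking $\chi=1$ locally in (2.4) shows that $\theta=\rho/\det D\Phi$ is constant. Near $\partial\Omega$ the matrix $D\Phi$ is orthogonal and $\rho=1$, so $\theta=1$. Taking $\chi=x_j$ locally shows that $\Phi^{-1}$ has a bounded weak gradient. This proves (c). $\square$

*Proof of Theorem 3.1.* Write $w=u_\eta$, $u=u_{\eta+\xi}$ and $g=\log(u/w)$. Both $g$ and $k_\eta(\xi)$ lie in $H^1\cap L^\infty$ and have boundary value $\ell$, so $q\in H_0^1(\Omega)$.

Picone's identity states that
$$\sigma\nabla w\cdot\nabla w-\sigma\nabla u\cdot\nabla(w^2/u)=w^2\sigma\nabla g\cdot\nabla g.$$
The function $w^2/u$ has boundary value $f_{\eta-\xi}$. Integrating and using (2.2), we get
$$\begin{aligned}\int_\Omega w^2\sigma\nabla g\cdot\nabla g\,dx={}&\langle\Lambda(\lambda)f_\eta,f_\eta\rangle-\langle\Lambda(\mu)f_{\eta+\xi},f_{\eta-\xi}\rangle\\&+|\xi|^2\langle\Lambda'(\lambda)f_\eta,f_\eta\rangle.\end{aligned}\tag{3.3}$$
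For $\varphi\in H^1\cap L^\infty$, the product rule gives
$$E_\lambda(w\varphi)=\int_\Omega w^2\sigma\nabla\varphi\cdot\nabla\varphi\,dx+E_\lambda(w,w\varphi^2).\tag{3.4}$$
For $\varphi=g$, the last term is $\langle\Lambda(\lambda)f_\eta,\ell^2f_\eta\rangle$. Combining (3.3), (3.4) and (2.1), we obtain
$$J(\eta,\xi)=E_\lambda(wg)-\langle\Lambda(\lambda)(\ell f_\eta),\ell f_\eta\rangle=E_\lambda(wg-v)=E_\lambda(wq).$$
For $\varphi=q$, the last term of (3.4) vanishes, and (3.2) follows.

In the homogeneous medium $g=\ell$. Also $v=\ell f_\eta$, because $\xi\cdot\eta=0$. Hence $q=0$. $\square$

## 4. Enclosure method

In this section the medium is isotropic. For a unit vector $\omega$ and $\varepsilon,\tau>0$, define the indicator function
$$I_\varepsilon(\omega,\tau)=\sup\{J(\eta,\xi):\ \eta\cdot\xi=0,\ |\eta-\tau\omega|\le\varepsilon\tau,\ |\xi|\le\varepsilon\tau\}.$$
Theorem 1.1 is a consequence of the following formula.

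**Theorem 4.1.** *For every unit vector $\omega$,*
$$h(\omega)=\lim_{\varepsilon\to0}\ \limsup_{\tau\to\infty}\ \frac{\log I_\varepsilon(\omega,\tau)}{2\tau}.\tag{4.1}$$

The outer limit exists by monotonicity in $\varepsilon$. If $D$ is empty, both sides equal $-\infty$, so we assume $D\ne\emptyset$. Let $R=\sup_\Omega|x|$. The proof needs two lemmas.

**Lemma 4.2.** *There are $C,N$ such that, for large $|\eta|$, $\xi\cdot\eta=0$ and $|\xi|\le|\eta|$,*
$$J(\eta,\xi)\le C|\eta|^Ne^{h(\eta+\xi)+h(\eta-\xi)}.$$

*Proof.* Since $J$ vanishes for the homogeneous medium, we may replace $\Lambda$ by $\Lambda-\Lambda_0$ in (3.1). Note that $2h(\eta)\le h(\eta+\xi)+h(\eta-\xi)$.

The last two terms are estimated by Lemma 2.1, because $\ell f_\eta$ and $f_{\eta\pm\xi}$ are solutions for the homogeneous medium.

For the first term, let $v'$ be the solution for the homogeneous medium with boundary value $(1+\ell^2)f_\eta$. The maximum principle gives $|v'|\le C|\eta|^2f_\eta$. Interior estimates on balls of radius $1/|\eta|$ then give $\|v'\|_{\lambda,D}\le C|\eta|^3e^{h(\eta)}$, and Lemma 2.1 applies again.

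For the second term, put $s=u_\eta-f_\eta$. By (2.2),
$$\langle(\Lambda'-\Lambda_0')(\lambda)f_\eta,f_\eta\rangle=\int_D(\rho-1)u_\eta^2\,dx+\int_\Omega s^2\,dx+2\int_\Omega sf_\eta\,dx.$$
The first two integrals are $O(e^{2h(\eta)})$ by Lemma 2.2(b). For the third, let $z\in H^1_0(\Omega)$ solve $(-\Delta+\lambda)z=f_\eta$. The comparison principle gives
$$0\le z\le\frac{R-\eta\cdot x/|\eta|}{2|\eta|}\,f_\eta,$$
so $\|z\|_{\lambda,D}\le Ce^{h(\eta)}$ by interior estimates. Finally,
$$\int_\Omega sf_\eta\,dx=E^0_\lambda(z,s)=E^0_\lambda(z,u_\eta)=-(E_\lambda-E_\lambda^0)(z,u_\eta).$$
By Lemma 2.1 this is $O(|\eta|e^{2h(\eta)})$. $\square$

**Lemma 4.3.** *Suppose $\omega=e_n$, $0\in D$ and $h(\omega)=0$. Suppose also that, for some $\varepsilon_0,\kappa>0$,*
$$I_{\varepsilon_0}(\omega,\tau)\le e^{-4\kappa\tau}\quad\text{for all large }\tau.$$
*Then there are a ball $B$ centred at $0$ and functions $\psi,\Phi_1,\dots,\Phi_n\in H^1(B)$ such that, for each $\alpha\in\mathbb Z^n$,*
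$$\|\log u_\zeta-\psi-\zeta\cdot\Phi\|_{H^1(B)}=O(e^{-\kappa j}),\qquad\zeta=j\omega+\alpha,\quad j\in\mathbb N.\tag{4.2}$$
*Moreover, $\psi=0$ and $\Phi(x)=x$ on a nonempty open subset of $B\setminus D$.*

*Proof.* Write $F(\zeta)=\log u_\zeta$.

*Step 1: a lower bound for the weight.* By Lemma 2.2(c), we can choose $B=B(0,r)\Subset\Omega$ such that $F(\zeta)$ oscillates by at most $\kappa\tau$ on $B$ whenever $|\zeta|\le2\tau$ and $\tau$ is large. Choose $\varepsilon\le\varepsilon_0$ with $2R\varepsilon\le r/4$. Put $B_+=B\cap\{x_n>r/2\}$, which is disjoint from $D$.

If $|\zeta-\tau\omega|\le\varepsilon\tau$, then $h(\zeta)\ge0$, and $\zeta\cdot x-h(\zeta)\ge\tau r/4$ on $B_+$. Lemma 2.2(b) gives
$$\|u_\zeta/f_\zeta-1\|_{L^2(B_+)}\le Ce^{-\tau r/4}.\tag{4.3}$$
For large $\tau$ it follows that $u_\zeta\ge1$ somewhere in $B_+$. Hence $u_\zeta\ge e^{-\kappa\tau}$ on $B$.

The two expressions for $J$ in (3.2) control $u_\eta q$ and $u_\eta\nabla q$ in $L^2$. We conclude that
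$$\|F(\eta+\xi)-F(\eta)-k_\eta(\xi)\|_{H^1(B)}\le Ce^{-\kappa\tau}\tag{4.4}$$
for all pairs $(\eta,\xi)$ admitted in the definition of $I_\varepsilon(\omega,\tau)$.

*Step 2: second differences.* Put $\delta_b^2F(\zeta)=F(\zeta+b)-2F(\zeta)+F(\zeta-b)$. We claim that, for all fixed $\alpha,b\in\mathbb R^n$,
$$\|\delta_b^2F(\tau\omega+\alpha)\|_{H^1(B)}=O(e^{-\kappa\tau}).\tag{4.5}$$

First let $b\ne0$ and $|b\cdot\omega|\le\varepsilon|b|/2$. Let $\zeta=\tau\omega+\alpha$, and let $\eta$ be the point of the line $\zeta+\mathbb Rb$ closest to the origin. Then $\eta\cdot b=0$ and $|\zeta-\eta|\le\varepsilon\tau/2+|\alpha|$. For large $\tau$, the three points $\zeta$ and $\zeta\pm b$ therefore have the form $\eta+\xi$ with $(\eta,\xi)$ admissible. Since $k_\eta$ is linear, (4.4) implies (4.5).

For general $b$, choose $p\perp\omega$ so long that $p$ and $p\pm b$ are all covered by the first case. Then (4.5) follows from the identity
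$$2\delta_b^2F(\zeta)=\delta^2_{p+b}F(\zeta)+\delta^2_{p-b}F(\zeta)-\delta_p^2F(\zeta+b)-\delta_p^2F(\zeta-b).$$

*Step 3: the affine limit.* Sum (4.5) twice with $b=\omega$. For each $\alpha\in\mathbb R^n$ we obtain $P_\alpha,Q_\alpha\in H^1(B)$ such that
$$F(j\omega+\alpha)=jP_\alpha+Q_\alpha+O(e^{-\kappa j}).$$
By (4.5), $Q_{\alpha+b}+Q_{\alpha-b}=2Q_\alpha$ for all $\alpha,b$. Thus $\alpha\mapsto Q_\alpha-Q_0$ is additive. Replacing $j$ by $j+1$ shows that $P_\alpha=Q_{\alpha+\omega}-Q_\alpha$. This proves (4.2) with $\psi=Q_0$ and $\Phi_i=Q_{e_i}-Q_0$.

By (4.2) and (4.3), the function $\psi+(j\omega+\alpha)\cdot(\Phi-x)$ tends to zero in measure on $B_+$ for each $\alpha\in\mathbb Z^n$. Hence $\psi=0$ and $\Phi=x$ there. $\square$

*Proof of Theorem 4.1.* By Lemma 4.2, the upper limit in (4.1) is at most $h(\omega)+2R\varepsilon$. So the right side of (4.1) is at most $h(\omega)$. Suppose it is strictly smaller.

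By (3.2), moving the origin to $x_0$ multiplies $J(\eta,\xi)$ by $e^{-2\eta\cdot x_0}$. This shifts both sides of (4.1) by the same amount. After a translation and a rotation, the hypotheses of Lemma 4.3 therefore hold. Let $B,\psi,\Phi$ be given by that lemma.

Fix $\varphi\in C_c^\infty(B)$ and put $F_\zeta=\psi+\zeta\cdot\Phi$. The expression
$$\int_B\Big(-\sigma\nabla F_\zeta\cdot\nabla\varphi+(\sigma|\nabla F_\zeta|^2-|\zeta|^2\rho)\varphi\Big)\,dx$$
is a polynomial in $\zeta$. By (2.3) and (4.2), it tends to zero along $\zeta=j\omega+\alpha$ for every $\alpha\in\mathbb Z^n$. It must therefore vanish identically. Comparing coefficients gives, in $B$,
$$\begin{gathered}\sigma\nabla\Phi_i\cdot\nabla\Phi_j=\rho\,\delta_{ij},\\ \operatorname{div}(\sigma\nabla\Phi_i)+2\sigma\nabla\psi\cdot\nabla\Phi_i=0,\\ \operatorname{div}(\sigma\nabla\psi)+\sigma|\nabla\psi|^2=0.\end{gathered}\tag{4.6}$$
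In particular, $\Phi$ is Lipschitz.

We check that $\psi$ is bounded. The continuous functions $\psi_j=\log u_{j\omega}-j\Phi_n$ converge to $\psi$ in $L^2(B)$ at an exponential rate. By Lemma 2.2(c), their $C^\beta$ seminorms are $O(j)$. Interpolation shows that $\|\psi_{j+1}-\psi_j\|_{L^\infty(B)}$ decays exponentially, so the convergence is uniform.

Thus $a=e^\psi$ belongs to $H^1(B)\cap L^\infty_+(B)$. Test the second equation of (4.6) with $a^2\varphi$ and the third with $a\varphi$. We obtain (2.5) with $\sigma_0=\rho_0=1$. Lemma 2.4 now gives $\sigma=\rho=1$ in $B$, which contradicts $0\in D$. $\square$

**Remark 4.4.** Isotropy was used only in Lemma 2.4. It cannot be dropped, because $J$ vanishes identically for the media (1.2).

## 5. Variable backgrounds

Let $(\sigma_0,\rho_0)$ be any smooth isotropic medium, and let $g=(\rho_0/\sigma_0)\,dx^2$. Suppose the isotropic medium $(\sigma,\rho)$ has the same DN maps for all $\lambda\ge0$. In this section
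$$D=\operatorname{supp}(|\sigma-\sigma_0|+|\rho-\rho_0|),$$
and $G$ is the unbounded component of $\mathbb R^n\setminus D$.

**Theorem 5.1.** *Every minimizing $g$-geodesic with endpoints in $G$ is contained in $G$.*

We first derive Theorem 1.3. The argument is Birkhoff's curve shortening; compare [29].

*Proof of Theorem 1.3.* Take $\Omega$ centred at $0$ with radius $R$. A geodesic that leaves $\overline\Omega$ never returns. Fix $\iota>0$ smaller than a quarter of the injectivity radius.

Consider the compact set of closed geodesic $N$-gons with vertices in $\overline\Omega$ and sides of length at most $\iota$. Let $T$ replace the vertices by the midpoints of the sides. The sum $\mathcal E$ of the squared side lengths does not increase under $T$. It stays the same only for a constant polygon or an equilateral closed geodesic. Since there are no closed geodesics, compactness and Dini's theorem give $\mathcal E\circ T^k\to0$ uniformly.

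Sweep out $\partial\Omega$ by the circles
$$\{p\}\times\partial B\big(0,\sqrt{R^2-|p|^2}\big)\subset\mathbb R^{n-2}\times\mathbb R^2,\qquad|p|\le R.$$
For large $N$, replacing these circles by inscribed regular $N$-gons gives a homotopic map $S^{n-1}\to G$.

Sliding the vertices along the sides joins each polygon to its image under $T$. By Theorem 5.1, the polygons remain in $G$. After finitely many steps they are all arbitrarily short. We then contract each one to its first vertex by moving the other vertices along minimizing geodesics, again within $G$. Constant polygons stay fixed throughout.

The resulting map factors through the disc $|p|\le R$. Hence $\partial\Omega$ is null-homotopic in $G$. This is impossible if $G$ omits a point of $\Omega$, so $D$ is empty. $\square$

For Theorem 5.1, let $L=\rho^{-1}\operatorname{div}\sigma\nabla$, a self-adjoint operator on $L^2(\mathbb R^n,\rho\,dx)$. Its intrinsic distance is
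$$d(x,y)=\sup\{\varphi(x)-\varphi(y):\ \varphi\text{ Lipschitz},\ \sigma|\nabla\varphi|^2\le\rho\text{ a.e.}\},$$
which is comparable to $|x-y|$. Define $L_0$ and $d_0$ in the same way, so that $d_0$ is the distance of $g$. We use four known results.

- **(A) Tataru's theorem** [18, 28]. If $\psi\in L^2$ and $\cos(t\sqrt{-L_0})\psi$ vanishes on an open set $Y$ for $|t|<s$, then $\psi=0$ on $\{d_0(\cdot,Y)<s\}$.
- **(B) Finite propagation speed** [31]. The function $\cos(t\sqrt{-L})\varphi$ is supported in $\{d(\cdot,\operatorname{supp}\varphi)\le|t|\}$.
- **(C) Norris's theorem** [23]. The heat kernel of $L$ satisfies $4t\log p_t(x,y)\to-d(x,y)^2$ as $t\to0$.
- **(D) Nash's bound** [32]. We have $\|e^{tL}\|_{L^2\to L^\infty}\le Ct^{-n/4}$.

Statements (B)–(D) hold for measurable coefficients. Statement (A) is needed only for the smooth medium.

*Proof of Theorem 5.1.*

*Step 1: an intertwining isometry.* Let $\lambda>0$, and let $\varphi$ be supported outside $\overline\Omega$. In $\Omega$, replace $(\lambda-L_0)^{-1}\varphi$ by the solution of (1.1) with the same boundary value. Equality of the DN maps shows that the result is $(\lambda-L)^{-1}\varphi$.

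The two resolvents of $\varphi$ thus agree outside $\Omega$, and by unique continuation they agree in $G$. Symmetry and a second use of unique continuation extend this to all $\varphi\in L^2(G)$. Consequently
$$\langle F(L)\varphi,\varphi'\rangle=\langle F(L_0)\varphi,\varphi'\rangle,\qquad\varphi,\varphi'\in L^2(G),$$
for every bounded Borel function $F$. In particular the heat kernels agree on $G\times G$, and (C) gives
$$d=d_0\quad\text{on }G\times G.\tag{5.1}$$

As in the boundary control method, the rule $F(L_0)\varphi\mapsto F(L)\varphi$, for $\varphi\in L^2(G)$, extends to a linear isometry $U$. By (A), its domain is all of $L^2(\rho_0\,dx)$. We do not need it to be onto. It satisfies $UF(L_0)=F(L)U$, and $U\psi=\psi$ on $G$.

Let $\psi\in C_c^\infty(\mathbb R^n)$ and fix an integer $k>n/4$. Writing $(1-tL)^{-k}$ as an integral of the semigroup and using (D), we get
$$\|U\psi\|_{L^\infty}\le Ct^{-n/4}\|(1-tL_0)^k\psi\|_{L^2}.\tag{5.2}$$
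Both $U\psi$ and $LU\psi=UL_0\psi$ are therefore bounded, so $U\psi\in H^1$ is continuous. For each $z\in\mathbb R^n$, the map $\mu_z:\psi\mapsto U\psi(z)$ is a distribution.

*Step 2: the support of $\mu_z$.* Let $y\in G$, and let $Y\subset G$ be a small ball around $y$. By (A), any $\psi$ supported in $\{d_0(\cdot,y)<s\}$ lies in the closed span of the waves $\cos(t\sqrt{-L_0})\varphi$ with $|t|<s$ and $\varphi\in C_c^\infty(Y)$. Apply $U$, use (B), and shrink $Y$ to $y$. We find that $U\psi$ is supported in $\{d(\cdot,y)\le s\}$. Hence
$$x\in\operatorname{supp}\mu_z\quad\Longrightarrow\quad d(z,y)\le d_0(x,y)\ \text{ for all }y\in G.\tag{5.3}$$

Suppose that a minimizing geodesic with endpoints $y_\pm\in G$ leaves $G$. It then contains a point $x_0\in\partial G\subset D$. After shortening it slightly, we may assume that it continues to minimize beyond both endpoints.

By continuity of the cut time, there are neighbourhoods $W$ of $x_0$ and $Y\subset G$ of $y_+$ with the following property. For $x\in W$ and $y\in Y$, the minimizing geodesic from $y$ to $x$ extends beyond $x$, as a minimizing geodesic, to a point $y'\in G$.

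If in addition $x\in\operatorname{supp}\mu_z$, then (5.1) and (5.3) give
$$d_0(y,y')\le d(z,y)+d(z,y')\le d_0(x,y)+d_0(x,y')=d_0(y,y').$$
Thus $d_0(x,\cdot)=d(z,\cdot)$ on $Y$. The value and gradient of $d_0(x,\cdot)$ at $y_+$ determine $x$. So $W\cap\operatorname{supp}\mu_z$ contains at most one point.

If there is such a point $x$, apply (5.2) to $\psi((\cdot-x)/\epsilon)$ with $t=\epsilon^2$. The right side stays bounded as $\epsilon\to0$, so $\mu_z|_W$ contains no derivatives of the point mass. It is therefore a multiple of $\delta_x$.

*Step 3: local rigidity.* Choose $\chi\in C_c^\infty(W)$ equal to $1$ near $x_0$, and set
$$a=U\chi,\qquad\Phi_i=U(x_i\chi)/U\chi.$$
Since $x_0\in\overline G$, continuity gives $a(x_0)=1$ and $\Phi(x_0)=x_0$. Choose a small ball $B$ around $x_0$ on which $a>1/2$, such that $\chi=1$ near $B\cup\Phi(B)$. By Step 2,
$$U\psi=a\,(\psi\circ\Phi)\quad\text{in }B,\qquad\psi\in C_c^\infty(W).$$
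The relation $LU\psi=UL_0\psi$ with $\psi=\chi$ gives $\operatorname{div}(\sigma\nabla a)=0$ in $B$. For general $\psi$ it then becomes
$$\operatorname{div}\big(a^2\sigma\nabla(\psi\circ\Phi)\big)=a^2\rho\,(L_0\psi)\circ\Phi.$$
Take $\psi=x_i\chi$ and $\psi=x_ix_j\chi$, and use the product rule. This yields
$$\operatorname{div}(a^2\sigma\nabla\Phi_i)=a^2\rho\,\frac{\partial_i\sigma_0}{\rho_0}\circ\Phi,\qquad\frac\sigma\rho\nabla\Phi_i\cdot\nabla\Phi_j=\Big(\frac{\sigma_0}{\rho_0}\circ\Phi\Big)\delta_{ij}.$$
By the chain rule, these two identities imply the middle equation of (2.5).

On the nonempty open set $B\cap G$ we have $a=1$, $\Phi=x$ and $\sigma=\sigma_0$. Lemma 2.4 shows that the two media coincide in $B$. This contradicts $x_0\in D$. $\square$

**Remark 5.2.** Theorem 5.1 makes no assumption on closed geodesics. For any smooth background, the media agree at every point that can be reached from the exterior by repeatedly adjoining minimizing geodesics. We do not know whether the hypothesis of Theorem 1.3 can be removed.

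## References

[1] M. Anderson, A. Katsuda, Y. Kurylev, M. Lassas, M. Taylor, Boundary regularity for the Ricci equation, geometric convergence, and Gel'fand's inverse boundary problem, *Invent. Math.* 158 (2004).

[2] K. Astala, M. Lassas, L. Päivärinta, Calderón's inverse problem for anisotropic conductivity in the plane, *Comm. PDE* 30 (2005).

[3] K. Astala, L. Päivärinta, Calderón's inverse conductivity problem in the plane, *Ann. of Math.* 163 (2006).

[4] M. Belishev, An approach to multidimensional inverse problems for the wave equation, *Dokl. Akad. Nauk SSSR* 297 (1987).

[5] M. Belishev, Y. Kurylev, To the reconstruction of a Riemannian manifold via its spectral data (BC-method), *Comm. PDE* 17 (1992).

[6] T. Brander, B. Harrach, M. Kar, M. Salo, Monotonicity and enclosure methods for the $p$-Laplace equation, *SIAM J. Appl. Math.* 78 (2018).

[7] P. Caday, M. de Hoop, V. Katsnelson, G. Uhlmann, Reconstruction of piecewise smooth wave speeds using multiple scattering, *Trans. AMS* 372 (2019).

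[8] V. Candiani, J. Dardé, H. Garde, N. Hyvönen, Monotonicity-based reconstruction of extreme inclusions in electrical impedance tomography, *SIAM J. Math. Anal.* 52 (2020).

[9] P. Caro, K. Rogers, Global uniqueness for the Calderón problem with Lipschitz conductivities, *Forum Math. Pi* 4 (2016).

[10] L. Chen, Y. Jiang, H. Liu, L. Tao, Determining $W^{1,n}$ conductivities for Calderón's problem in $\mathbb R^n$, arXiv:2610.01529.

[11] N. Filonov, Second-order elliptic equation of divergence form having a compactly supported solution, *J. Math. Sci.* 106 (2001).

[12] B. Fuglede, Harmonic morphisms between Riemannian manifolds, *Ann. Inst. Fourier* 28 (1978).

[13] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 1983.

[14] B. Harrach, M. Ullrich, Monotonicity-based shape reconstruction in electrical impedance tomography, *SIAM J. Math. Anal.* 45 (2013).

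[15] M. Ikehata, Reconstruction of the support function for inclusion from boundary measurements, *J. Inverse Ill-Posed Probl.* 8 (2000).

[16] M. Ikehata, The enclosure method for inverse obstacle scattering problems with dynamical data over a finite time interval, *Inverse Problems* 26 (2010).

[17] M. Ikehata, M. Kawashita, On the reconstruction of inclusions in a heat conductive body from dynamical boundary data over a finite time interval, *Inverse Problems* 26 (2010).

[18] A. Katchalov, Y. Kurylev, M. Lassas, *Inverse Boundary Spectral Problems*, Chapman & Hall/CRC, 2001.

[19] R. Kohn, M. Vogelius, Identification of an unknown conductivity by means of measurements at the boundary, *SIAM–AMS Proc.* 14 (1984).

[20] Y.-H. Lin, The anisotropic Calderón problem: rigidity near the Euclidean metric, arXiv:2609.17261.

[21] S. Muñoz-Thon, P. Stefanov, Local rigidity of conformally Euclidean metrics for the anisotropic Calderón problem, arXiv:2609.13400.

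[22] A. Nachman, Reconstructions from boundary measurements, *Ann. of Math.* 128 (1988).

[23] J. Norris, Heat kernel asymptotics and the distance function in Lipschitz Riemannian manifolds, *Acta Math.* 179 (1997).

[24] L. Oksanen, Rakesh, M. Salo, Rigidity in the Lorentzian Calderón problem with formally determined data, preprint, 2024.

[25] OpenAI, Smooth anisotropic uniqueness in the Calderón problem from one boundary patch, preprint, 2026, github.com/openai/math.

[26] Yu. Reshetnyak, *Space Mappings with Bounded Distortion*, AMS, 1989.

[27] A. Tamburrino, G. Rubinacci, A new non-iterative inversion method for electrical resistance tomography, *Inverse Problems* 18 (2002).

[28] D. Tataru, Unique continuation for solutions to PDE's; between Hörmander's theorem and Holmgren's theorem, *Comm. PDE* 20 (1995).

[29] G. Thorbergsson, Closed geodesics on non-compact Riemannian manifolds, *Math. Z.* 159 (1978).

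[30] J. Väisälä, Discrete open mappings on manifolds, *Ann. Acad. Sci. Fenn. Ser. A I* 392 (1966).

[31] A. Sikora, Riesz transform, Gaussian bounds and the method of wave equation, *Math. Z.* 247 (2004).

[32] E. B. Davies, *Heat Kernels and Spectral Theory*, Cambridge University Press, 1989.
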